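\documentclass[reqno,12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem*{Remarks*}{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\EE}{\mathbf E}
\newcommand{\OK}{\mathcal O_{\K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
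\newcommand{\cX}{\mathcal X}
\newcommand{\oo}{\mathfrak o}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Values of $E$-functions satisfy the Subspace Theorem up to an absolute factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fischler and Rivoal have shown that a non-zero linear form in $N$ values of $E$-functions, over a number field of degree $d$, is at least $cH^{1-dN^d-\eps}$ in modulus, where $H$ is the house of its coefficients. We replace $dN^d$ with $\frac{11}3dN$. For linearly independent values we replace the house itself with the prime-to-$S$ parts of the norms of the individual coefficients. Both bounds follow from an extension of the Schmidt-Schlickewei Subspace Theorem, in which an arbitrary system of linear forms whose coefficients are values of $E$-functions enters with exponent $3/11$. It holds at all heights and involves no assumption on the functions. The conjectural exponent $1$ is not reached.
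\end{abstract}

\section{Introduction}

An $E$-function is a series $\sum_{n\ge0}a_nz^n/n!$ with algebraic coefficients which satisfies a non-zero linear differential equation over $\Qbar(z)$, and such that the conjugates of $a_n$ and a common denominator of $a_0,\ldots,a_n$ are bounded by $C^{n+1}$ for some $C$. This class goes back to Siegel, and contains $e^z$ and Bessel's function $J_0$. We view $\Qbar$ inside $\C$, and write $\EE$ for the $\Qbar$-algebra of values of $E$-functions at algebraic points. The house of an algebraic number is the largest modulus of its conjugates.

Over $\Q$, Shidlovskii \cite{shid} has obtained an optimal linear independence measure for the values of a solution of a differential system. For other number fields the reference result is the following \cite[Theorem 1]{FR}.

\begin{thmx}[Fischler-Rivoal]\label{thFR}
Let $\K$ be a number field of degree $d$, let $z_0\in\K$, and let $f_1,\ldots,f_N\in\K[[z]]$ be $E$-functions which make up a solution of a first-order linear differential system over $\K(z)$. For any $\eps>0$ there is $c>0$ such that, if $\lambda_1,\ldots,\lambda_N\in\OK$ have house at most $H$, then $\sum_j\lambda_jf_j(z_0)$ is zero or has modulus greater than $cH^{1-dN^d-\eps}$.
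\end{thmx}

The box principle suggests $dN$ in place of $dN^d$. Since then, Fischler and Rivoal \cite{FR2} have proved that irrational values at rational points of $E$-functions in $\Q[[z]]$ have irrationality exponent $2$. For polynomials of degree $D$ in $e^\alpha$ they have obtained an exponent close to $4d^2D$ \cite{FR3}. Adamczewski and Faverjon \cite{AF1,AF2} have given general algebraic independence measures, with exponent $CD^t$; here $t$ is a transcendence degree and $C$ depends on the functions and the point.

Our first result is within an absolute factor of the expected exponent. With $x_+=\max(x,0)$, define for $n\ge1$
\[
\Psi_n(t)=t-1+\Big(1-\frac tn\Big)_+^n,\qquad
\frac1{\kappa_n}=\max_{W\ge0}\bigg(W-2\Big(\int_0^W\Psi_n(t)\,dt\Big)^{1/2}\bigg).
\]
Since $\Psi_n(t)\le\Psi_{n+1}(t)\le t-1+e^{-t}$, the sequence $(\kappa_n)$ is non-decreasing, and $W=1$ gives $1/\kappa_n\ge1-2\sqrt{1/2-1/e}=0.2730\ldots$ We have
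\[
\kappa_2=\frac94\qquad\text{and}\qquad\kappa_n<\frac{11}3\ \text{ for all }n.
\]
If $S$ is a finite (possibly empty) set of primes and $\lambda\in\OK\setminus\{0\}$, we let $N_S(\lambda)$ be the largest divisor of $|N_{\K/\Q}(\lambda)|$ with no prime factor in $S$.

\begin{theo}\label{th1}
Let $\K$ be a number field of degree $d$, let $\xi_1,\ldots,\xi_N\in\EE$, and put $\kappa=\kappa_{dN}<11/3$. Let $S$ be a finite set of primes and $\eps>0$. There exists $c>0$ with the following properties, where $\lambda_1,\ldots,\lambda_N\in\OK$, $\Lambda=\sum_j\lambda_j\xi_j$, and $H$ is the largest house of the $\lambda_j$.
\begin{itemize}
\item[$(i)$] If $\Lambda\ne0$, then $|\Lambda|>cH^{1-\kappa dN-\eps}$.
\item[$(ii)$] If $\xi_1,\ldots,\xi_N$ are linearly independent over $\Qbar$ and no $\lambda_j$ is zero, then
\[
|\Lambda|>c\,H^{-\eps}\max_j|\lambda_j|\ \prod_{j=1}^NN_S(\lambda_j)^{-\kappa}.
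\]
\end{itemize}
\end{theo}

\begin{Remarks*}
-- The integer $N$ counts the terms of $\Lambda$, and is not the size of a differential system. The field $\K$ need not contain the Taylor coefficients or the points.

-- Assertion $(i)$ improves the exponent of Theorem \ref{thFR} whenever $N^{d-1}\ge4$. In the other cases Theorem \ref{thFR} can be sharper. It is also effective, whereas our constant $c$ is not.

-- For algebraic $\xi_j$, inequalities of the shape $(ii)$ hold with exponent $1$ in place of $\kappa$ when no subsum vanishes \cite{evertse}. If the $\lambda_j$ are $S$-units, $(ii)$ differs from the trivial upper bound only by the factor $H^{-\eps}$.
\end{Remarks*}

With $\K=\Q$, assertion $(ii)$ has the following special cases. The first one is an analogue for algebraic exponents of a theorem of Baker \cite{baker}, who has $1+\eps$ instead of $11/3$ when the $\alpha_j$ are rational. The second one is of Ridout's type.

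\begin{coro}
Let $\alpha_1,\ldots,\alpha_N$ be distinct algebraic numbers. There is $c>0$ such that for all non-zero integers $a_1,\ldots,a_N$,
\[
|a_1e^{\alpha_1}+\cdots+a_Ne^{\alpha_N}|>c\,|a_1\cdots a_N|^{-11/3}\max_j|a_j|.
\]
\end{coro}

\begin{coro}
Let $\xi\in\EE$ be transcendental, $S$ a finite set of primes, and $\eps>0$. There is $c>0$ such that $|\xi-a/b|>c\,b^{-\eps}N_S(ab)^{-9/4}$ for all integers $a\ne0$, $b\ge1$.
\end{coro}

Our second result, from which Theorem \ref{th1} is deduced, deals with a full system of linear forms. We extend each $p$-adic absolute value to $\Qbar$, and put $|\cdot|_\infty=|\cdot|$, $S^+=S\cup\{\infty\}$ and $\|x\|=\max_i|x_i|$.

\begin{theo}\label{th2}
Let $n\ge2$, and let $L_1,\ldots,L_n$ be linearly independent linear forms in $n$ variables with coefficients in $\EE$. For each $p\in S^+$, let $M_{p,1},\ldots,M_{p,n}$ be linearly independent linear forms with coefficients in $\Qbar$. Let $\eps>0$ and $0\le\theta\le1/\kappa_n$, for instance $\theta=3/11$. Then the non-zero solutions $x\in\Z^n$ of
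\[
\prod_{i=1}^n\Big(|L_i(x)|^{\theta}\,|M_{\infty,i}(x)|^{1-\theta}\prod_{p\in S}|M_{p,i}(x)|_p\Big)\le\|x\|^{-\eps}
\]
lie in finitely many proper subspaces of $\Q^n$.
\end{theo}

The case $\theta=0$ is the Subspace Theorem of Schmidt and Schlickewei \cite{schl}. We fall short of the statement one would like, which is the other endpoint.

\begin{conj}\label{conj1}
Theorem \ref{th2} holds with $\theta=1$.
\end{conj}

This would give $\kappa=1$ in Theorem \ref{th1}, hence the conjecture of \cite{FR} that irrational elements of $\EE$ have irrationality exponent at most $2$. Theorem \ref{th1} gives $9/2$.

\medskip

The proof follows Roth's method, in the form given by Faltings and W\"ustholz \cite{FW}. Each of $m$ solutions of very different sizes receives its own variable $z$. The $E$-functions enter through first integrals of the dual system, which is a way of viewing Chudnovsky's graded Pad\'e approximants \cite{chud,FR2}. Shidlovskii's lemma is replaced with a version of Faltings' product theorem \cite{falt} along a vector field. Widely separated weights along a transcendental curve, and series truncated according to these weights, are also features of the recent work \cite{pi} on $\pi$. Coefficients of negligible height are handled as moving targets, in the spirit of \cite{vojta}, and dimensions are counted with Okounkov bodies \cite{KK,BC}.

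The paper is organized as follows. In \S\ref{sec2} we collect the tools. Theorem \ref{th2} is proved in \S\ref{sec3}, up to a zero estimate established in \S\ref{sec4}. We deduce Theorem \ref{th1} in \S\ref{sec5}, and indicate in \S\ref{sec6} where the factor $\kappa_n$ is lost.

\section{Main tools}\label{sec2}

The height $\hgt(\mathcal Q)$ of a finite family $\mathcal Q$ of algebraic numbers, or of polynomials over $\Qbar$, is the absolute logarithmic Weil height of the projective point formed by $1$ and all coefficients. We refer to \cite{BG} for its standard properties.

\subsection{A variety attached to $E$-functions}\label{ssec21}

Let $(f_j)$ be a finite family of $E$-functions in $\Q[[z]]$. By Andr\'e's theory \cite[\S4]{andre}, each $f_j$ is annihilated by an operator in $\Q[z,d/dz]$ whose leading coefficient is a power of $z$, and which has a basis of solutions $(E_1,\ldots,E_\mu)z^{\Gamma_0}$, where the $E_i$ are $E$-functions and $\Gamma_0$ is triangular with rational entries.

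The direct sum of the companion systems is a system $zY'=BY$ with $B\in M_a(\Q[z,1/z])$. It has a fundamental matrix $E(z)z^{\Gamma_0}$, where the entries of $E$ are $E$-functions divided by powers of $z$. The logarithmic derivative of $\det E$ is a Laurent polynomial and $\det E$ has exponential type, so $\det E$ is a monomial times $e^{\beta z}$ with $\beta\in\Qbar$. Hence the entries of $E^{-1}$ are of the same kind. Let $Y_j$ be the solution equal to ${}^t(f_j,f_j',\ldots)$ in the $j$-th block and to $0$ elsewhere. Let $g^0\in\Z^a$ be the vector equal to ${}^t(1,0,\ldots,0)$ in each block.

Choose $q\ge1$ such that $q\Gamma_0$ has integer eigenvalues. Write its Jordan decomposition as $\Sigma-{}^t\Gamma$ with $\Gamma$ nilpotent, and put
\[
A(z)=-q\,{}^tB(z^q),\qquad F(z)={}^t\big(E(z^q)z^\Sigma\big)^{-1},\qquad\varphi_j(z,g)={}^tY_j(z^q)\,g,
\]
where $g={}^t(g_1,\ldots,g_a)$ consists of variables. Then $F(z)z^\Gamma$ is a fundamental matrix of $zg'=Ag$. The entries of $F^{\pm1}$ belong to the ring $\mathcal E$ spanned by the $z^lf(z^q)$, with $l\in\Z$ and $f$ an $E$-function. We fix $c_0$ such that $z^{c_0}F^{\pm1}$ have no pole. The derivation
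\[
\nabla=z\,\partial_z+\sum_l(Ag)_l\,\partial_{g_l}
\]
kills $\varphi_j$, and $\varphi_j(1,g^0)=f_j(1)$. Its flow is $(z,g)\mapsto(z(1+\zeta),\Xi(z,\zeta)g)$, where
\begin{equation}\label{eqXi}
\Xi(z,\zeta)=F(z(1+\zeta))\,(1+\zeta)^\Gamma F(z)^{-1}.
\end{equation}
Let $u^0=F(1)^{-1}g^0$, so that $\bg(z)=F(z)z^\Gamma u^0$ is the solution with $\bg(1)=g^0$. Its Taylor coefficients at $1$ are rational. The Zariski closure $\cT$ of its graph is therefore a geometrically irreducible variety over $\Q$. Let $I\subset\Qbar[z,g]$ be its ideal, and $\cM=\Qbar((z))$.

\begin{prop}\label{prop1}
\begin{itemize}
\item[$(i)$] $\cT$ is smooth at $(1,g^0)$. After renumbering, it has local coordinates $z,g_1,\ldots,g_{a'}$ there, for some $a'\le a$.
\item[$(ii)$] Put $g=F(z)u$. Then $\varphi_j$ is a linear form in $u$ with coefficients in $\Qbar$, and $I\cM[g]=J\cM[u]$ for a prime ideal $J\subset\Qbar[u]$ which vanishes at $u^0$.
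\item[$(iii)$] Fix an integer $C\ge1$. For an integer $T\ge2$ let
\begin{equation}\label{eqw}
w=\prod_{p\le T}p^{\frac1{q(p-1)}},\qquad\text{so that}\quad\hgt(w)=\log w=\tfrac1q\log T+O(1).
\end{equation}
Truncate $\varphi_j$ modulo $z^{CT}$ and $z^{2c_0}\Xi$ modulo $\zeta^T$, and put $z=wy$. The results are polynomials of degree $O(T)$ and height $O(T)$.
\end{itemize}
\end{prop}

\begin{proof}
$(i)$ The flow preserves $\cT$, hence its singular locus. If this locus contained $(1,g^0)$, it would contain the graph of $\bg$, which is dense. Moreover $dz$ is non-zero on the tangent vector $\nabla$.

$(ii)$ In the variables $z,u$ we have $\nabla=z\partial_z+\sum_l(\Gamma u)_l\partial_{u_l}$, so $\nabla-l$ is nilpotent on $z^l\Qbar[u]_{\le\rho}$ for any bound $\rho$ on the degree. This proves the assertion on $\varphi_j$. If $\sum_lz^lQ_l(u)$ lies in $I\cM[g]$, a suitable polynomial in $\nabla$ isolates a given term modulo an arbitrarily high power of $z$. The ideal is stable under $\nabla$ and its part of degree $\le\rho$ is $z$-adically closed, so it contains each $Q_l$. Thus it equals $J\cM[u]$ for an ideal $J$ of $\Qbar[u]$.

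An element of $\Qbar(z,\bg)$ is a rational function of $\log z$ with coefficients meromorphic on $\C$. If it is algebraic over $\Qbar(z)$, it is therefore meromorphic on $\C$, hence in $\Qbar(z)$. So $\Qbar(z,\bg)/\Qbar(z)$ is a regular extension, and $I\cM[g]$ and $J$ are prime.

Let $Q\in J$. Write $Q(F^{-1}g)=\sum_l\phi_lQ_l$ with $\phi_l\in\mathcal E$ linearly independent over $\Qbar(z)$ and $Q_l\in\Qbar(z)[g]$. Then each $Q_l$ lies in $I\,\Qbar(z)[g]$. Substituting $\bg$ gives $Q(z^\Gamma u^0)=0$, so $Q(u^0)=0$.

$(iii)$ The numbers $w^{ql}/l!$, for $l=O(T)$, are integral at the primes $p\le T$. The other primes contribute $e^{O(T)}$ to their common denominator, and all their conjugates are at most $e^{w^q}=e^{O(T)}$. So for any $\phi\in\mathcal E$, the first $O(T)$ coefficients of $\phi(wy)$ make up a family of height $O(T)$. This settles $\varphi_j$. The equation $(1+\zeta)\partial_\zeta\Xi=A(z(1+\zeta))\Xi$ shows that the coefficient of $\zeta^l$ in $\Xi$ is a Laurent polynomial of degree $O(l)$ in $z$. Hence only $O(T)$ coefficients of $F^{\pm1}$ matter in \eqref{eqXi}. Finally $(1+\zeta)^\Gamma$ is a polynomial in $\log(1+\zeta)$, so its truncation has height $O(T)$.
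\end{proof}

\subsection{An arithmetic B\'ezout inequality}

The next lemma is of a standard type. We prove it by a perturbation in the manner of \cite{canny}.

\begin{lem}\label{lembez}
Let $\mathcal Q$ be a finite subset of $\Qbar[Y_1,\ldots,Y_M]$ with degrees in $Y_j$ at most $d_j\ge1$, and put $\mathfrak h=\hgt(\mathcal Q)+\log\#\mathcal Q+\sum_jd_j$. Let $Y$ be an irreducible component of its zero set, and $\mathfrak m$ the length of the local ring of $\mathbb A^M$ at $Y$ modulo $\mathcal Q$. Let $(Y_j)_{j\in B_0}$ be a transcendence basis of $\Qbar(Y)$, let $j_0\notin B_0$, and put $B=B_0\cup\{j_0\}$, $\Pi=\prod_{j\notin B}d_j$. Let $Q$ be the irreducible polynomial in $(Y_j)_{j\in B}$ that vanishes on $Y$, with one coefficient equal to $1$. Then
\[
\mathfrak m\deg_{Y_j}Q=O(d_j\Pi)\quad(j\in B),\qquad\mathfrak m\hgt(Q)=O(\mathfrak h\Pi),
\]
with constants depending only on $M$. In particular $\mathfrak m=O(\prod_{j\notin B_0}d_j)$.
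\end{lem}

\begin{proof}
Let $b=M-\#B_0$. Choose $b$ linear combinations $Q_j$ ($j\notin B_0$) of elements of $\mathcal Q$ such that $Y$ is still a component of their zero set. Generic coefficients are suitable, so we may take roots of unity.

Give $Y_j$ the weight $1/d_j$ for $j\notin B_0$; then $Q_j$ has weighted degree at most $b$. Over $\Qbar[\lambda,(Y_j)_{j\in B_0}]$, the quotient by the relations $Y_j^{(b+1)d_j}=\lambda Q_j$ is thus free on the monomials of degrees less than $(b+1)d_j$. Multiplication by $Y_{j_0}$ maps a basis monomial to another one, with $O(\Pi)$ exceptions. These are reduced in at most $b(b+1)$ rounds of substitution, since each round lowers the weighted degree by at least $1$. Bounding a determinant column by column, we see that the characteristic polynomial of this multiplication, written in the variable $Y_{j_0}$, has degrees $O(d_j\Pi)$ and height $O(\mathfrak h\Pi)$.

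Let $\widetilde Q$ be its leading coefficient with respect to $\lambda$. Give algebraically independent complex values to $(Y_j)_{j\in B_0}$. A point of $Y$ above these values is an isolated zero of the $Q_j$, of multiplicity at least $\mathfrak m$. As $\lambda\to\infty$, at least $\mathfrak m$ solutions of the perturbed system, counted with multiplicity, tend to it. Therefore $Q^{\mathfrak m}$ divides $\widetilde Q$. We conclude by Gelfond's inequality on the heights of factors \cite[\S1.6]{BG}.
\end{proof}

\subsection{Slopes and concave functions}

Let $V$ be a finite-dimensional $\Q$-vector space. A basis of $V\otimes\C$ with real weights defines a decreasing filtration of $V\otimes\C$, hence of the complexification of any subquotient of $\Sym^rV$. Given finitely many such bases, the \emph{slope} of a non-zero subquotient is the sum, over the filtrations, of the mean of the jumps. For a quotient of $\Sym^rV$, this mean is the largest mean weight of a basis consisting of monomials.

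\begin{lem}[Faltings-W\"ustholz]\label{lemFW}
If $V$ has slope $\mu$ and no subspace has larger slope, then every non-zero quotient of $\Sym^rV$ has slope at least $r\mu$.
\end{lem}

\begin{proof}
For bases defined over a number field, this follows from the semistability of tensor products of semistable filtered spaces \cite[Theorem 4.1]{FW}. In general, the coordinates of the bases generate a $\Q$-algebra of finite type. Let $U$ be the finite-dimensional $\Q$-subspace spanned by the minors of the coordinate matrices. Some homomorphism from this algebra to $\Qbar$ is injective on $U$: take a Noether normalization, and send the variables to algebraic numbers of rapidly increasing degrees. This specialization preserves the slopes of all subspaces of $V$, and can only lower those of the quotients of $\Sym^rV$.
\end{proof}

We denote by $\langle\cdot\rangle$ the mean value of a function on a convex body (a point, in dimension $0$).

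\begin{lem}\label{lemconc}
Let $D\ge0$ be a bounded concave function on the interior of a convex body of dimension $s\le n-1$. Then
\[
\sup_{W\ge0,\ \nu>0}\Big(W-\frac{\langle(W-D)_+^2\rangle}{2\nu}-\nu\Big)\ge\frac{\langle D\rangle}{\kappa_n}.
\]
\end{lem}

\begin{proof}
The case $D=0$ is clear, so by homogeneity we assume $\langle D\rangle=1$. We claim that $\langle(t-D)_+\rangle\le\Psi_{s+1}(t)$ for $t\ge0$. This is an equality if $s=0$. Otherwise let $\phi(t)$ be the proportion of the body on which $D>t$, and $\phi_0(t)=(1-t/(s+1))_+^s$. By the Brunn-Minkowski inequality, $\phi^{1/s}$ is concave where it is positive, and $\phi(0)=1$. So $\phi-\phi_0$ is first non-negative and then non-positive, and its integral is $0$. Hence
\[
\langle(t-D)_+\rangle=t-\int_0^t\phi\le t-\int_0^t\phi_0=\Psi_{s+1}(t).
\]
Integrating gives $\frac12\langle(W-D)_+^2\rangle\le\int_0^W\Psi_n$. It remains to optimize $\nu$ and $W$.
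\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec3}

Assume that the theorem fails. Then there is a sequence of solutions $x$ of which every proper subspace contains only finitely many terms. We omit the index, and put $h=\log\|x\|\to\infty$. In Steps 1 and 2, limits and the words ``almost all'' refer to a fixed non-principal ultrafilter on the set of indices.

\medskip

\noindent\textbf{Step 1: the variety of the solutions.}
There are real weights $c(L_i)$ and $c(M_{p,i})$ such that $|L_i(x)|\le e^{-c(L_i)h+o(h)}$, $|M_{p,i}(x)|_p\le e^{-c(M_{p,i})h+o(h)}$ and
\[
\sum_i\Big(\theta c(L_i)+(1-\theta)c(M_{\infty,i})+\sum_{p\in S}c(M_{p,i})\Big)>0.
\]
So the space $V$ of rational linear forms has positive slope, when the first two filtrations are scaled by $\theta$ and $1-\theta$. Replace $V$ with a subspace of maximal slope, and $x$ with the values of a basis of it with integer coefficients. The induced filtrations have adapted bases which are linear combinations of the old forms, over $\EE$ or $\Qbar$ respectively, and which satisfy the same kind of bounds. The dimension $n$ does not increase. We may thus assume that Lemma \ref{lemFW} applies with $\mu>0$. From now on $x\in\Z^n\setminus\{0\}$ and $\|x\|=O(e^h)$.

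Let $\cK$ be the field of sequences of rational numbers of height $o(h)$, modulo equality for almost all indices. The homogeneous polynomials over $\cK$ that vanish at $x$ generate a prime ideal, which defines a variety $Z\subset\mathbb P^{n-1}$ of dimension $s\le n-1$. A sequence of rationals algebraic over $\cK$ has height $o(h)$, so $Z$ is geometrically integral.

Let $k$ be the field $\Qbar\otimes_\Q\cK$, let $\bigoplus_r\cA_r$ be the homogeneous coordinate ring of $Z$ over $k$, and put $\chi(r)=\dim\cA_r$. For $p\in S$, a \emph{$p$-form} of degree $r\ge1$ is a non-zero element of $\cA_r$. An \emph{$\infty$-form} is a non-zero element of $\EE\otimes_{\Qbar}\cA_r$. For a $p$-form $P$ we put
\[
v_p(P)=-\lim h^{-1}\log|P(x)|_p\in[-r,+\infty].
\]
By Liouville's inequality, $v_\infty$ is finite on $\cA_r\setminus\{0\}$ and defines a valuation of $k(Z)$, trivial on $k$.

\medskip

\noindent\textbf{Step 2: a convex body.}
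By Hironaka's theorem, $Z$ has a smooth projective model over $k$ on which those $M_{\infty,i}$ that are non-zero on $Z$ cut out a divisor with simple normal crossings support. Take a closed point $o$ in the closure of the center of $v_\infty$, and let $\delta=[k(o):k]$. We may assume that the coordinate $X_n$ does not vanish at $o$. Choose local parameters $\pi_1,\ldots,\pi_s$ at $o$ in which each non-zero $M_{\infty,i}/X_n$ is a monomial times a unit. Put $\omega_j=v_\infty(\pi_j)\ge0$, and order exponents $\gamma\in\mathbb N^s$ first by $\omega\cdot\gamma$, then lexicographically.

For a $p$-form $P$ of degree $r$, expand $P/X_n^r$ as a series in $\pi$. Let $\ini P$ be the least exponent that occurs. The corresponding \emph{initial coefficient} lies in the domain $\EE\otimes_{\Qbar}k(o)$, so initial terms are multiplicative. Linear independence is understood over the fraction field of $\EE\otimes_{\Qbar}k$. Define the affine function
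\[
G^0(\gamma)=\omega\cdot\gamma+v_\infty(X_n).
\]
An element of the local ring at $o$ lies in the ideal generated by the monomials of its expansion, and $v_\infty\ge0$ on that ring. Hence
\begin{equation}\label{eqG0}
v_\infty(P)\ge rG^0(r^{-1}\ini P)\quad\text{for }P\in\cA_r\setminus\{0\},
\end{equation}
with equality for the non-zero $M_{\infty,i}$.

Let $\Delta\subset\R^s$ be the closed convex hull of all points $\ini P/\deg P$; it is the same for all $p$. Finitely many elements of $k(Z)$ can be written as quotients of forms with a common denominator. So the pairs $(\deg P,\ini P)$ generate $\Z^{s+1}$, and there are $\delta$ forms with the same degree, the same initial exponent, and independent initial coefficients.

We use the following rounding argument. Take finitely many forms $P_j$ whose pairs generate $\Z^{s+1}$, and a compact set in the interior of the convex hull of their points. If $\gamma\in r^{-1}\Z^s$ lies in this set, then $(r,r\gamma)$ is a non-negative real combination of the pairs. Changing its coefficients by an arbitrarily small multiple of $r$, we can make them all $\gg r$. Round them down, and correct the error by a bounded integer combination. For large $r$ this gives a product of the $P_j$ of degree $r$ and initial exponent $r\gamma$. Reserving one factor for the $\delta$ forms above, we obtain $\delta$ such products with independent initial coefficients.

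Since $\chi(r)=O(r^s)$, it follows that $\Delta$ has finite volume, so it is a convex body. Each exponent accounts for at most $\delta$ dimensions, so
\begin{equation}\label{eqchi}
\chi(r)\sim\delta\vol(\Delta)\,r^s.
\end{equation}
Let $C_0$ exceed $\max_\Delta G^0$ and all the weights $c(\cdot)$. For $p\in S^+$, let $G_p$ be the least concave function such that
\[
G_p\Big(\frac{\ini P}{\deg P}\Big)\ge\min\Big(\frac{v_p(P)}{\deg P},C_0\Big)\quad\text{for all $p$-forms }P.
\]
It is bounded and continuous on the interior of $\Delta$, and \eqref{eqG0} gives $G_\infty\ge G^0\ge-1$. We claim that
\begin{equation}\label{eqpos}
\theta\langle G_\infty\rangle+(1-\theta)\langle G^0\rangle+\sum_{p\in S}\langle G_p\rangle>0.
\end{equation}
Indeed, fix $r$. A basis of the degree $r$ equations of $Z$ defines, for almost all indices, a quotient of $\Sym^rV$ of dimension $\chi(r)$. Lemma \ref{lemFW} applies to it. There are finitely many sets of monomials, so we obtain for each filtration $\chi(r)$ monomials independent on $Z$, with total scaled mean weight at least $r\mu$. Order such a family by decreasing weights. Combine each element with the previous ones, and clear denominators, so as to make the initial terms independent. Then each exponent occurs at most $\delta$ times. An element with initial exponent $r\gamma$ has weight at most $rG_\infty(\gamma)$, $rG^0(\gamma)$ or $rG_p(\gamma)$, according as it comes from the $L_i$, the $M_{\infty,i}$ or the $M_{p,i}$. Letting $r\to\infty$ and using \eqref{eqchi} proves \eqref{eqpos}.

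By Lemma \ref{lemconc} applied to $G_\infty-G^0$, there are $W\ge0$ and $\nu>0$ such that
\begin{equation}\label{eqmu}
\sum_{p\in S^+}\mu_p>\nu,
\end{equation}
where
\[
\mu_p=\langle G_p\rangle\quad(p\in S),\qquad\mu_\infty=\Big\langle G^0+W-\frac{(G^0+W-G_\infty)_+^2}{2\nu}\Big\rangle.
\]

Let $\eta>0$ be small. Constants in $O(\eta)$ will depend only on the data introduced so far. Take a compact convex set $\Delta'$ in the interior of $\Delta$, with $\vol\Delta'\ge(1-\eta)\vol\Delta$. On $\Delta'$, the function $G_p$ is a uniform limit of the concave envelopes given by finite sets of forms. The rounding argument thus provides finitely many $p$-forms, called \emph{$p$-generators}, with real weights $b(P)\le v_p(P)$ and the following property.
\begin{itemize}
\item[(a)] For large $r$ and each $\gamma\in\Delta'\cap r^{-1}\Z^s$, there are $\delta$ products of $p$-generators of degree $r$, with initial exponent $r\gamma$, independent initial coefficients, and total weight at least $r(G_p(\gamma)-\eta)$.
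\end{itemize}
We denote these products by $P_\iota$, and the corresponding points by $\gamma_\iota$. Their number is $(1-O(\eta))\chi(r)$.

Every $E$-function is a $\Qbar$-linear combination of $E$-functions in $\Q[[z]]$ (see \cite[Chapter 3, Lemma 12]{shid}). So we may write each $\infty$-generator as $P=\sum_jf_j(1)P_j$ with $P_j\in\cA_{\deg P}$, where the $f_j\in\Q[[z]]$ are $E$-functions whose values at $1$ are linearly independent over $\Qbar$. Then $\ini P_j\ge\ini P$ whenever $P_j\ne0$. We apply \S\ref{ssec21} to these $f_j$.

Assume that $x'=(x_1/x_n,\ldots,x_s/x_n)$ is a transcendence basis of $\cK(Z)$. For $s<j<n$, let $\Phi_j\in\cK[X_1,\ldots,X_s,X_j]$ be an irreducible equation of $x_j/x_n$ over $\cK(x')$.

We now specialize. The objects above involve finitely many elements of $\cK$, and one Galois number field $\LL$. By generic freeness and constructibility of geometric integrality, for almost all indices $Z$ specializes to a geometrically integral variety over $\Q$, which contains $x$ and has Hilbert function $\chi$. The model and the parameters specialize too, $o$ becomes a set of $\delta$ points, and expansions have coefficients in $\C^\delta$. A condition $\ini P_j\ge\gamma$ is membership in an ideal generated by finitely many monomials, so it persists. The initial coefficients of the generators remain invertible, and the $\delta$ chosen ones remain independent, because finitely many norms and determinants are non-zero. Hence (a) persists for all large $r$ at once.

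From now on $Z$ and $\cA_r$ denote the specialized objects, over $\Qbar$. We pass to an ordinary subsequence along which (a) and the following properties hold.
\begin{itemize}
\item[(b)] The $p$-generators for $p\in S$, and the components $P_j$ of the $\infty$-generators, have coefficients in $\LL$ and height $o(h)$. Every $p$-generator satisfies $|P(x)|_p\le e^{-b(P)h+o(h)}$.
\item[(c)] The $\Phi_j$ have rational coefficients, bounded degree and height $o(h)$. They vanish on the chart $X_n=1$ of $Z$, and $\partial\Phi_j/\partial X_j$ does not vanish at $x/x_n$.
\item[(d)] For each $C$ there is $c>0$ such that, from some term on, no non-zero polynomial over $\Qbar$ of degree at most $C$ and height at most $ch$ vanishes at $x'$.
\end{itemize}
For rational polynomials, (d) expresses that $x'$ is algebraically independent over $\cK$. In general, the span of the conjugates of a polynomial $Q$ of bounded degree contains a non-zero rational polynomial of height $O(1+\hgt Q)$, which reduces (d) to that case.

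\medskip

\noindent\textbf{Step 3: the functions attached to one solution.}
Let $\cR=\Qbar[u]/J$ and $\mathcal H(\rho)=\dim\cR_{\le\rho}$. By Proposition \ref{prop1}, $\mathcal H(\rho)$ is also the rank over $\Q(z)$ of the monomials $g^\beta$, $|\beta|\le\rho$, on $\cT$. It is eventually a polynomial of degree $a'$. Fix an integer $C_1$ such that $C_1\ge b(P)+\deg P$ for all generators, and such that $\rho=C_1r$ satisfies $\mathcal H(\rho-r)\ge(1-\eta)\mathcal H(\rho)$ for large $r$.

Take a term of the sequence. Put $T=\lceil qh/\log h\rceil$ and define $w$ by \eqref{eqw}, so that
\[
T\log w\sim h,\qquad T=o(h).
\]
Let $\cX$ be the product of $\cT$ and of the chart $X_n=1$ of $Z$. Let $\cV$ be the space of functions on $\cX$ spanned by
\begin{equation}\label{eqV}
z^lg^\beta X^\alpha,\qquad0\le l<\nu rT,\quad|\alpha|=r,
\end{equation}
where $g^\beta$ ranges over $\mathcal H(\rho)$ monomials of degree $\le\rho$ that are independent over $\Q(z)$ on $\cT$. Then $\dim\cV=\lceil\nu rT\rceil\mathcal H(\rho)\chi(r)$.

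The \emph{lift} of an $\infty$-generator $\sum_jf_j(1)P_j$ is $\sum_j\varphi_j(z,g)P_j(X)$. Its \emph{truncated lift} is the truncation of this series modulo $z^{C_1T}$. Both keep the weight of the generator. A \emph{$p$-monomial} is a product $z^lg^\beta P$ with $l\ge0$, where $P$ has degree $r$ in $X$ and is as follows.
\begin{itemize}
\item If $p\in S$, then $P$ is a product of $p$-generators and of variables $X_i$, the latter of weight $0$. We require $l<\nu rT$ and $|\beta|\le\rho$. The \emph{level} of the monomial is $b/r$, where $b$ is the sum of the weights of the factors of $P$.
\item If $p=\infty$, then $P$ is a product of truncated lifts and of variables $X_i$, the latter of weight $-1$. We require that $|\beta|$ plus the number of lifts be at most $\rho$. The level is $(b+l/T)/r$.
\end{itemize}

\begin{prop}\label{prop2}
Let $h$ and $r$ be large, and $p\in S^+$. There are a basis of $\cV$, and bounded numbers $\tau$ attached to its elements, with mean at least $\mu_p-O(\eta)$, such that each basis element is on $\cX$ a linear combination of $p$-monomials of level at least its number $\tau$, with $l=O(rT)$.
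\end{prop}

\begin{proof}
For $p\in S$, complete the $P_\iota$ to a basis of $\cA_r$ by monomials in $X$, and use (a).

Let $p=\infty$ and $\oo=\Qbar[[z]]$. We work in $\cM\otimes\cR_{\le\rho}\otimes\cA_r$, which contains $\cV$. For $-1\le\tau\le\max_\Delta G^0+W$, let $\cU^\tau$ be the $\oo$-module generated by the $\infty$-monomials of level at least $\tau$. Since $C_1\ge b(P)+\deg P$, this module is unchanged if truncated lifts are replaced with lifts. Note that $\cV\subset\cU^{-1}$.

Let $\cA(\tau)\subset\cA_r$ consist of the forms whose expansion involves only exponents $r\gamma$ with $G^0(\gamma)\ge\tau-W$. Let $\mathcal I(\tau)$ be the set of $\iota$ such that $G^0(\gamma_\iota)\ge\tau-W$. The $P_\iota$ with $\iota\in\mathcal I(\tau)$ lie in $\C\otimes\cA(\tau)$, and the other ones are independent modulo this space. Hence
\[
\dim\cA(\tau)=\#\mathcal I(\tau)+O(\eta)\chi(r).
\]
For $\iota\in\mathcal I(\tau)$, the product $\widehat P_\iota$ of the lifts of the factors of $P_\iota$ lies in $\cR_{\le r}\otimes\cA(\tau)$, by Proposition \ref{prop1}$(ii)$. The $\widehat P_\iota$ are independent over the domain $\cR$, because they specialize to the $P_\iota$ at $u^0$. So $\mathcal F=\cR_{\le\rho}\otimes\cA(\tau)$ contains the direct sum of the spaces $\cR_{\le\rho-r}\widehat P_\iota$, with codimension $O(\eta)\mathcal H(\rho)\chi(r)$.

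Passing from $g$ to $u$, or back, creates a pole of order at most $c_0\rho$. Thus the subspace $\cV(\tau)$ of $\cV$ obtained by replacing $\cA_r$ with $\cA(\tau)$ lies in $z^{-c_0\rho}\oo\mathcal F$. Similarly $\cU^\tau$ contains
\[
z^{c_0\rho+\lceil rT(\tau-G_\infty(\gamma_\iota)+\eta)_+\rceil}\,\oo\,\cR_{\le\rho-r}\widehat P_\iota\qquad\text{and}\qquad z^{c_0\rho+\lceil rT(\tau+1)\rceil}\,\oo\mathcal F.
\]
Counting the coefficients that must vanish, and using $c_0\rho+1\le\eta rT$, we obtain
\[
\frac{\dim(\cV\cap\cU^\tau)}{\dim\cV}\ge\frac{\dim(\cV(\tau)\cap\cU^\tau)}{\dim\cV}\ge\frac1{\chi(r)}\sum_{\iota\in\mathcal I(\tau)}\Big(1-\frac{(\tau-G_\infty(\gamma_\iota))_+}\nu\Big)-O(\eta).
\]
Integrate with respect to $\tau$. The index $\iota$ contributes for $-1\le\tau\le G^0(\gamma_\iota)+W$. So a basis adapted to the filtration $(\cV\cap\cU^\tau)_\tau$ has mean jump at least $\mu_\infty-O(\eta)$.

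It remains to replace power series with polynomials. Homogenizing in $g$ yields finitely many $Q_j\in I$ such that, for every $\rho$, the $g^\beta Q_j$ of degree $\le\rho$ in $g$ generate $I_{\le\rho}$ over $\Qbar[z]$. The quotient $\Qbar[z][g]_{\le\rho}/I_{\le\rho}$ is torsion-free. So in $\oo[g]_{\le\rho}\otimes\cA_r$, an element of $\cV\cap\cU^\tau$ is an $\oo$-linear combination of $\infty$-monomials of level $\ge\tau$ and of the $g^\beta Q_jX^\alpha$. Put $l_0=\lceil rT(\tau+1)\rceil$. Discard the monomials with $l\ge l_0$, and truncate all coefficients modulo $z^{l_0}$. The error is a polynomial of degree $O(rT)$ in $z$, divisible by $z^{l_0}$. It is therefore a combination of $\infty$-monomials $z^lg^\beta X^\alpha$ of level $\ge\tau$.
\end{proof}

\noindent\textbf{Step 4: the auxiliary polynomial.}
Fix $m$ large in terms of $\eta$, $S$ and $\LL$, and then a small $\eta'\in(0,1)$. Choose $m$ terms of the sequence, labelled by $i=1,\ldots,m$, with $h_1$ large and $\log w_{i+1}\ge h_i^2$. Take $R$ large in terms of them, and $r_i=\lfloor R/h_i\rfloor$. Constants in $O(\cdot)$ do not depend on the chosen terms or on $R$, and $o(\cdot)$ refers to $h_1\to\infty$. In the list
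\begin{equation}\label{eqlist}
r_1T_1,\ r_1,\ r_2T_2,\ r_2,\ \ldots,\ r_mT_m,\ r_m,
\end{equation}
every term is $o(R)$, and the ratio of a term to the next one tends to infinity.

We work on $\mathbf X=\prod_i\cX_i$. \emph{Heights of polynomials are always computed in the variables $y_i=z_i/w_i$}, and we write $y_i^l$ in place of $z_i^l$ in \eqref{eqV} and in the $p$-monomials. The \emph{size} of the coordinate $y_i$ is $r_iT_i$, and that of any other coordinate of the $i$-th factor is $r_i$. A polynomial, or a family of polynomials, is \emph{small} if its height is $o(R)$ and its degree in each coordinate is $O(\text{size})$. By (b) and Proposition \ref{prop1}$(iii)$, the products of $m$ $p$-monomials, one for each factor, make up a small family.

The coordinates $y_i,g_{i,1},\ldots,g_{i,a'},X_{i,1},\ldots,X_{i,s}$ are called \emph{free}; they form a transcendence basis on $\mathbf X$. Any other coordinate $Y$ of the $i$-th factor satisfies an equation over the free coordinates of that factor, of bounded degree and height $o(h_i)$. If $a_Y$ is its leading coefficient, $a_YY$ satisfies a monic equation. Let $\mathcal B$ be the algebra defined by these monic equations. It is free of bounded rank over the polynomials in the free coordinates, and it maps to $\Qbar[\mathbf X]$. Repeated division shows the following.
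\begin{itemize}
\item[(e)] After multiplication by a common product of powers $a_Y^{O(r_i)}$, a small family is represented by elements of $\mathcal B$ whose coordinates make up a small family.
\end{itemize}

Let $\mathbf V=\bigotimes_i\cV_i$. For $p\in S^+$, let $\mathbf U_p\subset\Qbar[\mathbf X]$ be spanned by the products of $m$ $p$-monomials, with $l_i=O(r_iT_i)$, whose levels add up to at least $m(\mu_p-O(\eta))$. The last constant is one more than in Proposition \ref{prop2}. Apply Chebyshev's inequality to the tensor product of the bases of that proposition: $\mathbf V\cap\mathbf U_p$ has relative codimension $O(1/(m\eta^2))$ in $\mathbf V$, with a constant independent of $m$. Since $\mathbf X$ and $\mathbf V$ are defined over $\Q$ in the variables $z_i$, the same holds for each conjugate $\mathbf U_p^\sigma$, $\sigma\in\Gal(\LL/\Q)$. By the choice of $m$,
\[
\dim\Big(\mathbf V\cap\bigcap_{p,\sigma}\mathbf U_p^\sigma\Big)\ge\frac12\dim\mathbf V.
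\]
By (e), $\dim\mathbf U_p=O(\prod_iT_ir_i^{1+a'+s})=O(\dim\mathbf V)$. Choose bases of $\mathbf V$ and of each $\mathbf U_p^\sigma$ among their spanning products. Represent an element of the intersection by its coordinates in all these bases. This identifies the intersection with the solution space of a linear system in $O(\dim\mathbf V)$ unknowns. That space is defined over $\LL(w_1,\ldots,w_m)$, a field independent of $R$.

As equations we may take the equality of the various representations at those points of $\mathbf X$ where the free coordinates are roots of unity and no $a_Y$ vanishes. These points are Zariski dense, and their coordinates in the $i$-th factor have height $o(h_i)$. So each equation has height $o(R)$, and the solution space has height $o(R)\dim\mathbf V$. By the Bombieri-Vaaler form of Siegel's lemma \cite[\S2.9]{BG}, a non-zero subspace over a number field contains a non-zero vector whose height is at most that of the subspace divided by its dimension, plus a constant depending on the field. We obtain a non-zero $P\in\mathbf V\cap\bigcap\mathbf U_p^\sigma$ whose coordinates, in all these bases together, have height $o(R)$. In particular $P$ is a small polynomial.

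\medskip

\noindent\textbf{Step 5: the product formula.}
We parametrize each factor $\cX$ near $(1,g^0,x/x_n)$, by variables $\zeta$ and $t=(t_1,\ldots,t_{a'+s})$. Let $\widetilde\bg(\zeta)$ be $\bg(1+\zeta)$ truncated modulo $\zeta^T$, and put
\[
z=1+\zeta,\qquad g_j=\widetilde\bg_j(\zeta)+t_j\ \ (j\le a'),\qquad X_j=\frac{x_j}{x_n}+t_{a'+j}\ \ (j\le s).
\]
By Proposition \ref{prop1}$(i)$ and (c), the other coordinates are power series in $\zeta,t$ over $\Q$. In the $i$-th factor we give $\zeta$ the weight $1/(r_iT_i)$, and each $t_j$ the weight $1/r_i$. The \emph{index} of a function on $\mathbf X$ is the least weight of a monomial in its expansion. The following zero estimate is proved in \S\ref{sec4}.

\begin{prop}\label{prop3}
If $h_1$ is large enough, a small polynomial which is not zero on $\mathbf X$ has index at most $\eta'$.
\end{prop}

For each factor and each $p\le\infty$ there are radii $\varrho_p,\varrho'_p\le1$ such that
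\begin{equation}\label{eqrad}
\sum_p\log(1/\varrho_p)=O(\log w),\qquad\sum_p\log(1/\varrho'_p)=O(h),
\end{equation}
and such that the parametrization converges for $|\zeta|_p<\varrho_p$, $|t|_p<\varrho'_p$, where it satisfies:
\begin{itemize}
\item $|z|_p,|g|_p,|x_nX|_p\le1$ if $p$ is finite;
\item $|x_nX-x|_p\le e^{-C_1h}$ if $p\in S^+$;
\item $|z-1|\le1/2$ and $|g-\bg(z)|\le e^{-C_1h}$ if $p=\infty$.
\end{itemize}
Indeed, the remaining $g_j$ are fixed algebraic series in the local coordinates of $\cT$. By Eisenstein's theorem they have integer coefficients once these coordinates are scaled by a fixed integer $b_0$. We may also assume that the coefficient of $\zeta^l$ in $\bg(1+\zeta)$ has denominator dividing $l!\,b_0^l$. Since $|l!|_p\ge|w^q|_p^l$ for $l<T$, the radius $\varrho_p=|b_0^2w^q|_p$ is suitable for finite $p$, provided $\varrho'_p\le|b_0|_p$. With $\varrho_\infty=w^{-C_1-1}$ the truncation error of $\bg$ is at most $e^{-(C_1+1+o(1))h}$.

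For the remaining $X_j$, expand $\Phi_j$ at $x/x_n$ and divide by the value of $\partial\Phi_j/\partial X_j$. The coefficients obtained have height $O(h)$. Let $b_p\ge1$ be the maximum of $1$ and of their $p$-adic absolute values. The method of majorants gives convergence, and $|X_j-x_j/x_n|_p\le b_p|t|_p$, for $|t|_p<b_p^{-2}$ (up to constant factors if $p=\infty$). For $p\in S^+$ we shrink $\varrho'_p$ by a further factor $e^{-O(h)}$. This proves the assertion.

Now consider the expansion of $P\prod_ix_{i,n}^{r_i}$, that is, of $P$ with $x_nX$ in place of $X$ in each factor. By Proposition \ref{prop3} it has a non-zero coefficient $\varpi$ of weight at most $\eta'$. Let $\sigma\in\Gal(\Qbar/\Q)$, and let $\mathcal C_{\sigma,p}$ be the largest value of $|\sigma(\cdot)|_p$ on the coordinates found in Step 4. We bound the conjugate series on the polydiscs above.

For $p\in S^+$ we use the representation of $P$ in $\mathbf U_p^{\sigma^{-1}}$. For $p\in S$, the $p$-generators keep the bound in (b) on the polydisc. So do the truncated lifts for $p=\infty$, because $\varphi_j(z,\bg(z))=f_j(1)$ and the truncation error of $\varphi_j$ is at most $e^{-(C_1+o(1))h}$. Moreover $|z/\sigma(w)|^l\le e^{-lh/T+o(R)}$ for $l=O(rT)$. For $p\notin S^+$ we use the representation in $\mathbf V$. Put $\mathcal D_p=\sum_i\nu r_iT_i\log|1/w_i|_p$ for finite $p$. The logarithm of the supremum is then at most
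\[
\log\mathcal C_{\sigma,p}+
\begin{cases}
-m(\mu_\infty-O(\eta))R+o(R)&\text{if }p=\infty,\\
\mathcal D_p-m(\mu_p-O(\eta))R+o(R)&\text{if }p\in S,\\
\mathcal D_p&\text{otherwise.}
\end{cases}
\]
We have $\sum_p\mathcal D_p=m\nu R+o(R)$. Apply Cauchy's inequality to $\sigma(\varpi)$, average over $\sigma$ and sum over $p$. By \eqref{eqrad} and the product formula,
\[
0\le-mR\Big(\sum_{p\in S^+}\mu_p-\nu-O(\eta)\Big)+O(\eta'R)+o(R),
\]
where the constant in $O(\eta'R)$ does not depend on $\eta'$. This contradicts \eqref{eqmu} if $\eta$, and then $\eta'$, are small enough and $h_1$ is large enough. Theorem \ref{th2} is thus proved, subject to Proposition \ref{prop3}.

\section{The zero estimate}\label{sec4}

In this section we prove Proposition \ref{prop3}. Assume that $P$ is small, non-zero on $\mathbf X$, and of index greater than $\eta'$.

Use (e) to represent a non-zero multiple of $P$ in $\mathcal B$. Let $\mathcal N$ be the last non-zero coefficient of the characteristic polynomial of multiplication by this element. It is a non-zero small polynomial in the free coordinates. By the Cayley-Hamilton theorem, $P$ divides $\mathcal N$ in the domain $\Qbar[\mathbf X]$. So $\mathcal N$ has index greater than $\eta'$.

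We now work in the affine space with coordinates $y_i,g_{i,1},\ldots,g_{i,a},X_{i,1},\ldots,X_{i,s}$, of dimension $M=m(1+a+s)$, and we invert the $y_i$. Let $d_j$ be the size of the $j$-th coordinate, and $\mathbf p$ the point $(1/w_i,g^0,x'_i)_i$. Let $\mathcal Q$ consist of $\mathcal N$ and of the polynomials $Q(z_i,g_i)^{r_i}$, where $Q$ ranges over fixed generators of $I$. In the elements of $\mathcal Q$ substitute, in each factor,
\[
(z,g,X)\longmapsto\big(z(1+\zeta),\ \Xi(z,\zeta)g+t,\ X+t'\big),
\]
where $\zeta$ has weight $1/(r_iT_i)$ and the components of $t,t'$ have weight $1/r_i$. Let $\mathfrak I_\lambda$ be the ideal generated by the coefficients of the monomials in $\zeta,t,t'$ of weight at most $\lambda$.

Since $\zeta^{T}$ has the same weight as $t$, this ideal is unchanged if $\Xi$ is truncated modulo $\zeta^T$ in each factor. This has two consequences. First, $\mathfrak I_{\eta'}$ vanishes at $\mathbf p$. Second, by Proposition \ref{prop1}$(iii)$, for $\lambda\le1$ the ideal $\mathfrak I_\lambda$ is generated by a small family of $R^{O(1)}$ polynomials.

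Attach to $y_i$ the vector field $\nabla_i$, and to each other coordinate its partial derivative. Denote by $\partial_j$ the field attached to the $j$-th coordinate. Without truncation, the generators of $\mathfrak I_\lambda$ are obtained from $\mathcal Q$ by applying partial derivatives in $g,X$, and then operators $\binom{\nabla_i}l$. The bracket of $\nabla_i$ with $\partial_{g_{i,l}}$ is a combination of the $\partial_{g_{i,l'}}$ with coefficients in $\Q[z_i,1/z_i]$. It follows that
\begin{equation}\label{eqder}
\partial_j\mathfrak I_\lambda\subset\mathfrak I_{\lambda+1/d_j}.
\end{equation}

For $\lambda=0,\eta'/M,\ldots,\eta'$, choose nested irreducible components through $\mathbf p$ of the zero sets of the $\mathfrak I_\lambda$. Their dimensions lie between $0$ and $M-1$, so two consecutive ones coincide. We obtain a component $Y\ni\mathbf p$ of the zero set of some $\mathfrak I_\lambda$, on which $\mathfrak I_{\lambda+\eta'/M}$ vanishes. Let $\mathfrak m$ be the length of the local ring at $Y$ modulo $\mathfrak I_\lambda$.

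The differential forms dual to the $\partial_j$ are $dz_i/z_i$ and the components of $dg_i-A(z_i)g_i\,dz_i/z_i$ and of $dX_i$. Suppose that those with indices in a set $B_1$ restrict to a basis of the space $\Omega$ of differentials of $\Qbar(Y)$. We claim that
\begin{equation}\label{eqmult}
\mathfrak m\gg\prod_{j\notin B_1}d_j.
\end{equation}
Indeed the other fields are transversal to $Y$. So the maximal ideal at $Y$ has generators $\psi_j$, $j\notin B_1$, such that the matrix $(\partial_j\psi_l)$ is the identity on $Y$. Let $\alpha$ be a multi-index with $\alpha_j\le\eta'd_j/M^2$. If $Q\in\mathfrak I_\lambda$ has order $|\alpha|$ along $Y$, the coefficient of $\psi^\alpha$ in its initial form is $\partial^\alpha Q/\alpha!$ restricted to $Y$, which is zero by \eqref{eqder}. Hence these $\psi^\alpha$ are independent modulo the initial ideal, and \eqref{eqmult} follows.

Sort the coordinates into $2m$ groups according to their sizes $e_1>\cdots>e_{2m}$, listed in \eqref{eqlist}. Let $\Omega_l\subset\Omega$ be spanned by the dual forms of the $l$-th group. Since $y_i$ comes before $g_i$, the space $\Omega_1+\cdots+\Omega_l$ is also spanned by the differentials of the coordinates of the first $l$ groups. Choose a transcendence basis $B_0$ of coordinates greedily from the first group onwards, and $B_1$ greedily from the last group backwards. Lemma \ref{lembez} and \eqref{eqmult} give
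\[
\prod_{l<2m}\Big(\frac{e_l}{e_{l+1}}\Big)^{\dim(\Omega_1+\cdots+\Omega_l)+\dim(\Omega_{l+1}+\cdots+\Omega_{2m})-\dim\Omega}=\frac{\prod_{j\in B_0}d_j}{\prod_{j\in B_1}d_j}=O(1).
\]
The exponents are non-negative integers and the ratios tend to infinity. So all exponents vanish, that is,
\begin{equation}\label{eqsum}
\Omega=\Omega_1\oplus\cdots\oplus\Omega_{2m}.
\end{equation}
Let now $B_0$ be any transcendence basis with $\dim\Omega_l$ elements in the $l$-th group, for every $l$. Then \eqref{eqmult} holds with $B_0$ in place of $B_1$. For $j_0\notin B_0$, the polynomial $Q$ of Lemma \ref{lembez} therefore satisfies
\begin{equation}\label{eqQ}
\deg_jQ=O(d_j/d_{j_0}),\qquad\hgt(Q)=o(R/d_{j_0}).
\end{equation}

If $y_i$ were constant on $Y$, we could take $Q=y_i-1/w_i$. Then \eqref{eqQ} would give $\log w_i=o(R/(r_iT_i))=o(\log w_i)$, which is absurd. So $dz_i\ne0$ in $\Omega$. By \eqref{eqsum}, some tangent vector at the generic point of $Y$ takes the value $1$ on $dz_i/z_i$ and $0$ on all other dual forms. This vector is $\nabla_i$. Hence $Y$ is stable under the flow of each $\nabla_i$. Since $Y$ contains $\mathbf p$ and $\mathcal Q$ vanishes on $Y$, we deduce
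\[
\prod_i\big(\cT\times\{x'_i\}\big)\subset Y\subset\prod_i\big(\cT\times\mathbb A^s\big).
\]

For each $i$, complete $y_i,g_{i,1},\ldots,g_{i,a'}$ by some of the $X_{i,j}$ to a transcendence basis of the field generated on $Y$ by the coordinates of the $i$-th factor. By \eqref{eqsum}, the union $B_0$ of these sets is a transcendence basis to which \eqref{eqQ} applies. As $\mathcal N$ vanishes on $Y$, some $X_{i,j}$ is not in $B_0$. The corresponding polynomial $Q$ involves only free coordinates of the $i$-th factor. It has bounded degree in $X_i$ and height $o(h_i)$. It vanishes on $\cT\times\{x'_i\}$, so it becomes the zero polynomial when $X_i=x'_i$. Thus any non-zero coefficient of $Q$, with respect to $y_i,g_{i,1},\ldots,g_{i,a'}$, is a polynomial that contradicts (d). This proves Proposition \ref{prop3}, and completes the proof of Theorem \ref{th2}.

\section{Proof of Theorem \ref{th1}}\label{sec5}

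Identify $\OK^N$ with $\Z^{dN}$, so that $H$ is comparable to the maximum norm, and put $\theta=1/\kappa$. In both assertions $\Lambda\ne0$, so it is enough to show that the inequality with $c=1$ fails for only finitely many $\lambda=(\lambda_j)$. Assume the contrary. Let $U$ be a minimal $\Q$-subspace of $\K^N$ that contains infinitely many counterexamples, and $n=\dim U\le dN$. On a line, $|\Lambda|$ and $\max_j|\lambda_j|$ are proportional to $H$; hence $n\ge2$. We apply Theorem \ref{th2} to the lattice $U\cap\OK^N$, which is possible since $\kappa_n\le\kappa$.

\medskip

$(i)$ Take no finite prime. Let the $M_{\infty,i}$ be coordinates on $U$, and obtain the $L_i$ by replacing a suitable one with $\Lambda$. For a counterexample, the product in Theorem \ref{th2} is $O(|\Lambda|^\theta H^{n-\theta})=O(H^{-\theta\eps})$. So infinitely many counterexamples lie in a proper subspace of $U$, a contradiction.

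\medskip

$(ii)$ We may assume that $|\lambda_1|=\max_j|\lambda_j|$ for all our counterexamples. Among the linear forms $\lambda\mapsto\sigma(\lambda_j)$, where $\sigma$ ranges over the embeddings of $\K$, choose a basis $\mathcal B$ of the linear forms on $U$. All Galois conjugates of $\mathcal B$ are bases too. The geometric mean, over these conjugates, of
\begin{equation}\label{eqB}
\prod_{M\in\mathcal B}\ \prod_{p\in S^+}|M(\lambda)|_p
\end{equation}
is a product of factors $N_S(\lambda_j)^{1/d}\ge1$, in which each $j$ occurs at most $d$ times. Replacing $\mathcal B$ with a conjugate and keeping infinitely many counterexamples, we may assume that \eqref{eqB} is at most $\prod_jN_S(\lambda_j)$.

Write $\lambda_j=\sum_{M\in\mathcal B}a_{j,M}M(\lambda)$ on $U$, with $a_{j,M}\in\Qbar$. There is $M_0\in\mathcal B$ such that $a_{1,M_0}\ne0$ and $|M_0(\lambda)|\gg|\lambda_1|$ for infinitely many counterexamples. The coefficient of $M_0$ in $\Lambda$ is $\sum_ja_{j,M_0}\xi_j$, which is non-zero by linear independence. So we may take $\mathcal B$ as the system $(M_{p,i})_i$ for every $p\in S^+$, and obtain the $L_i$ by replacing $M_0$ with $\Lambda$. The product in Theorem \ref{th2} is then at most
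\[
\Big|\frac{\Lambda}{M_0(\lambda)}\Big|^\theta\prod_jN_S(\lambda_j)=O(H^{-\theta\eps}).
\]
Again this contradicts the minimality of $U$. Theorem \ref{th1} is proved.

\section{The origin of the factor $\kappa_n$}\label{sec6}

This section is a comment on the method, and is not used above. At a place of $S^+$, which is common to the $m$ solutions, Chebyshev's inequality allows us to work with mean values. The primes dividing $w_i$ come from the factorials in the $E$-functions, and those which contribute most to $\log w_i$ do not divide $w_1,\ldots,w_{i-1}$. There is no averaging at these primes: in Step 5 they cost the full normalized degree $\nu$ in $z_i$, and not the mean degree $\nu/2$.

If the cost were $\nu/2$, the expression in Lemma \ref{lemconc} would become
\[
W-\frac{\langle(W-D)_+^2\rangle}{2\nu}-\frac\nu2.
\]
With $\nu=W-\langle D\rangle$ and $W\to\infty$, this tends to $\langle D\rangle$, which is what Conjecture \ref{conj1} requires. We do not know how to make this saving.

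\bigskip

\noindent Keywords: $E$-functions, Linear independence measures, Subspace Theorem, Product theorem.

\medskip

\noindent MSC 2020: 11J82 (Primary), 11J87, 11J91 (Secondary)

\end{document}
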